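\documentclass{elsarticle}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{questi}[thm]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fill}{Fill}

\begin{document}

\title{Convergence of the activity diagram for chip-firing on the planar grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We drop $\rho n^2$ chips at random on the $n\times n$ torus and run the parallel chip-firing. We prove that the activity, as a function of $\rho$, converges almost surely to a deterministic nondecreasing function at every continuity point of that function. At the same densities, a Poisson chip configuration on $\Z^2$ has an activity, given by the same function. This establishes the existence of the limiting diagram in the model for which Bagnoli, Cecconi, Flammini and Vespignani observed a Devil's staircase. The proof describes the activity by a nonconvex, noncoercive difference equation, and combines a sharp threshold theorem with planar convex geometry.
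\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the activity of the parallel chip-firing on a large planar grid with randomly scattered chips. In the simulations of Bagnoli, Cecconi, Flammini and Vespignani \cite{BCFV}, the activity on the $n\times n$ torus, plotted against the density $\rho$ of chips, appears to approach a Devil's staircase. Limit theorems of this kind are known for dense graphs. Levine \cite{Levine} treated complete graphs through a circle map, and Kiss, Levine and T\'othm\'er\'esz \cite{KLT} treated Erd\H os--R\'enyi graphs through graphons. Neither method applies to the grid. There one knows the three stairs that are forced by the number of chips alone: in the model of \cite{BCFV} the activity is $0$ for $\rho<2$ \cite{BLS}, $\frac12$ for $3<\rho<4$ \cite{WL}, and $1$ for $\rho>5$ \cite{BCX}.

The simulations suggest two statements: the diagrams have a deterministic limit, and this limit is a Devil's staircase. We prove the first statement, for exactly the model that was simulated. We do not prove the second.

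\subsection{Preliminaries}

Our graph is $\Z^2$ or the torus $(\Z/n\Z)^2$, and a \emph{chip configuration} $\sigma$ assigns a non-negative integer to each vertex. A vertex fires by sending one chip to each of its four neighbors. As in \cite{KLT}, a vertex holding $k$ chips fires $\lfloor k/4\rfloor$ times in one step. The \emph{odometer} $u_t(x)$, the number of firings of $x$ in the first $t$ steps, therefore satisfies
\begin{equation}\label{e:odo}
u_0=0,\qquad u_{t+1}(x)=\Big\lfloor \tfrac14\Big(\sigma(x)+\sum_{y\sim x}u_t(y)\Big)\Big\rfloor .
\end{equation}
In \cite{BCFV} a vertex fires at most once per step. We call this the \emph{capped rule}. For it, the right side of \eqref{e:odo} is replaced by its minimum with $u_t(x)+1$.

On the torus, $u_t(x)/t$ tends to a limit $a(\sigma)$ that does not depend on $x$, the \emph{activity}. Both recursions are monotone in $\sigma$ and $u_t$, and commute with adding an integer to $u_t$. Hence $a$ is nondecreasing in $\sigma$ and, as in \cite{KLT},
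\begin{equation}\label{e:minmax}
\min_x u_t(x)\le t\,a(\sigma)\le\max_x u_t(x)\qquad\text{for every }t.
\end{equation}

Drop chips one by one at independent uniform vertices of the $n\times n$ torus. The \emph{activity diagram} $s_n(\rho)$ is the activity of the first $\lfloor\rho n^2\rfloor$ chips. We write $\P_\rho$ for the law under which the values $\sigma(x)$ are independent Poisson variables of mean $\rho$. A function of $R$ is \emph{negligible} if it is $O(R^{-k})$ for every $k$.

\subsection{Results}

\begin{thm}\label{t:torus}
There is a nondecreasing function $s:(0,\infty)\to[0,\infty)$ such that with probability $1$, for every $\rho>0$,
$$s(\rho-)\le\liminf_{n\to\infty}s_n(\rho)\le\limsup_{n\to\infty}s_n(\rho)\le s(\rho+).$$
In particular, $s_n\to s$ outside a deterministic countable set. For the capped rule the same holds with $\min\{s,1\}$ in place of $s$.
\end{thm}

Between the stairs, the runs in \cite{BCFV} gave different activities for different initial configurations. By Theorem \ref{t:torus}, this dispersion disappears in the limit at all but countably many densities. The limit is also the activity of the infinite system.

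\begin{thm}\label{t:plane}
On $\Z^2$, for all $\rho,\eps>0$, the $\P_\rho$-probability that $u_t(0)/t$ lies outside $[s(\rho)-\eps,\,s(\rho+)+\eps]$ is negligible in $t$. Hence, if $s$ is continuous at $\rho$, then almost surely $u_t(x)/t\to s(\rho)$ for every $x$. For the capped rule the same holds with $\min\{s,1\}$.
\end{thm}

\begin{questi}
Is $s$ continuous? Does it take every positive rational value on an interval of positive length?
\end{questi}

The theorems are homogenization results for a monotone difference equation, introduced in Section \ref{s:sub}. The equation is not convex. It is not coercive either, being invariant under integer changes of slope. Nonconvex Hamilton--Jacobi equations need not homogenize in ergodic media \cite{Ziliotto}. The positive results for finite-range media that we know of assume homogeneity, star-shaped level sets or an oriented dynamics \cite{AC,FS,GZ,DSZ}, and none of these is available here. The main obstacle is that a rare finite pile of chips may act as a pacemaker and change the firing rate arbitrarily far away.

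We proceed as follows. Sections \ref{s:valley} and \ref{s:growth} show that at one large scale, every slope admits with high probability either a flat subsolution or a flat supersolution. This colors the plane of slopes with two colors. In Section \ref{s:pits} we show that a color survives at all larger scales on any set of slopes that no convex curve can enclose, and that finite piles and holes spread a surviving color to the inside of convex curves. A lemma of plane geometry in Section \ref{s:final} shows that these two mechanisms decide every slope.

Comparison arguments for sandpiles go back to the least action principle \cite{FLP} and to Pegden and Smart \cite{PS}. Bou-Rabee used homogenization for stabilizing random sandpiles \cite{BR1}, and proved a shape theorem for the front of an explosion \cite{BR2}. Our obstacle problems and touching arguments are modeled on those of elliptic homogenization \cite{CSW,AS}. Claim \ref{c:align} is inspired by Bernstein's theorem that a bounded saddle surface over the plane is a cylinder. The probabilistic inputs are the inequalities of Harris and of Talagrand \cite{Tal}.

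\section{Subsolutions and supersolutions}\label{s:sub}

In this section we reduce both theorems to a dichotomy, Theorem \ref{t:dich}.

We work on $\Z^2$, with Euclidean norm $|\cdot|$ and graph Laplacian $\Delta$. The box $Q_r(x)$ consists of the lattice points within $\ell^\infty$-distance $r$ of $x$, and $Q_r=Q_r(0)$. For a set $A$ of lattice points, $\partial A$ is its outer vertex boundary and $\bar A=A\cup\partial A$. A vector $p$ also stands for the function $y\mapsto p\cdot y$. Positive constants $c,C$ may depend on fixed parameters, but not on scales.

\begin{defn}
A real function $\phi$ is an \emph{$\alpha$-subsolution} at $x$, and $\psi$ is an \emph{$\alpha$-supersolution} at $x$, if respectively
$$\sigma(x)+\sum_{y\sim x}\lfloor\phi(y)-\phi(x)-\alpha\rfloor\ge0,\qquad \sigma(x)+\sum_{y\sim x}\lceil\psi(y)-\psi(x)-\alpha\rceil\le3 .$$
We call $\alpha$ the \emph{speed}.
\end{defn}

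One should think of $\phi(x)$ as $u_t(x)-\alpha t$, a quantity also used in \cite{WL}.

\begin{lemma}\label{l:basic}
\begin{itemize}
\item[(a)] If $\phi$ is a $\beta$-subsolution and $\psi$ an $\alpha$-supersolution at $x$, with $\beta>\alpha$, then $\phi-\psi$ is larger at some neighbor of $x$ than at $x$.
\item[(b)] An $\alpha$-subsolution at $x$ remains one if we raise its values at the neighbors of $x$, add chips, decrease $\alpha$, or add an affine function with slope in $\Z^2$. Adding an $\eps$-Lipschitz function gives an $(\alpha-\eps)$-subsolution.
\item[(c)] If $\sigma(x)+\Delta\phi(x)\ge4\alpha+3$, then $\phi$ is an $\alpha$-subsolution at $x$. If $\sigma(x)+\Delta\psi(x)\le4\alpha$, then $\psi$ is an $\alpha$-supersolution at $x$.
\item[(d)] Let $Q$ be a box and $b:\bar Q\to\R$. Among the $\alpha$-subsolutions on $Q$ that are at most $b$ on $\bar Q$ there is a largest one $\Phi$, the \emph{obstacle solution}. It equals $b$ on $\partial Q$, and it is an $\alpha$-supersolution wherever $\Phi<b$. If $\phi\le b$ is an $\alpha$-subsolution on $A\subseteq Q$ and $\phi\le\Phi$ on $\partial A$, then $\phi\le\Phi$ on $A$.
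\end{itemize}
\end{lemma}
\begin{proof}
If (a) failed, each floor would be smaller than the corresponding ceiling, and summing would give $0\le3-4$. Part (b) is immediate. Part (c) follows from $\lfloor t\rfloor>t-1$, $\lceil t\rceil<t+1$ and integrality.

In (d), the competitors form a nonempty family by (c), and this family is closed under maxima and limits. So $\Phi$ exists. If $\Phi(x)<b(x)$, a small increase of $\Phi(x)$ must violate the inequality at $x$. Since $\lfloor t-\tau\rfloor=\lceil t\rceil-1$ for small $\tau>0$, this says that $\Phi$ is a supersolution at $x$. Finally, replacing $\Phi$ by $\max\{\phi,\Phi\}$ on $A$ gives a competitor.
\end{proof}

A function $\psi$ is an $\alpha$-supersolution for $\sigma$ if and only if $-\psi$ is a $(1-\alpha)$-subsolution for $7-\sigma$. This is the symmetry noticed in \cite{BCFV}. Accordingly, each statement below has a \emph{mirror image}, in which we exchange subsolutions and supersolutions, up and down, adding and removing chips, and lowering and raising the speed. The mirror image has the same proof, apart from one step in Proposition \ref{p:full} that we point out.

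Given the speed, let $X^+(Q,b)$ be the least oscillation of $\phi-b$ on $\bar Q$ over all subsolutions $\phi$ on $Q$. Thus $X^+(Q,b)=\max(b-\Phi)$. Define $X^-(Q,b)$ in the same way with supersolutions. Both increase with $Q$, and are unchanged if an affine function with integer slope is added to $b$. For positive speeds, applying (c) to paraboloids gives
\begin{equation}\label{e:trivial}
X^\pm(Q_r,0)\le Cr^2\big(1+\max_{Q_r}\sigma\big).
\end{equation}

\begin{defn}
The pair $(\rho,\alpha)$ is \emph{fast} if $\P_\rho(X^+(Q_T,0)>T^{3/4})$, computed at speed $\alpha$, is negligible in $T$. It is \emph{slow} if the same holds for $X^-$.
\end{defn}

\begin{thm}\label{t:dich}
If $\rho,\alpha>\eps>0$, then $(\rho+\eps,\alpha-\eps)$ is fast or $(\rho-\eps,\alpha+\eps)$ is slow.
\end{thm}

\begin{proof}[Proof of Theorems \ref{t:torus} and \ref{t:plane}]
Let $\phi\le0$ be an $\alpha$-subsolution on $Q_T$, and put $v_t=\lfloor\phi+\alpha t\rfloor$. For $y\sim x$ we have
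$$v_t(y)\ge\lfloor\phi(y)-\phi(x)-\alpha\rfloor+v_{t+1}(x),$$
so $\sigma(x)+\sum_{y\sim x}v_t(y)\ge4v_{t+1}(x)$. By induction, $u_t\ge v_t$ on $Q_{T-t}$. If $\alpha\le1$, then $v_{t+1}\le v_t+1$, so this also holds for the capped rule. Arguing in the same way with $\lceil\psi+\alpha t\rceil$, we get
\begin{equation}\label{e:compare}
\alpha T-X^+(Q_T,0)-1\le u_T(0)\le\alpha T+X^-(Q_T,0)+1 .
\end{equation}
The upper bound holds for both rules, and the capped odometer is also at most $T$.

For $T=\lfloor n/3\rfloor$ and Poisson chips, $u_T(x)$ has the same law on the torus as on $\Z^2$. So \eqref{e:minmax} and a union bound turn \eqref{e:compare} into bounds on $a(\sigma)$. As $a(\sigma)$ is at most a quarter of the average number of chips per vertex, every fast pair has $\alpha\le\rho/4$.

Let $s(\rho)$ be the supremum of $0$ and of all $\alpha>0$ with $(\rho,\alpha)$ fast. This function is nondecreasing, and $(\rho,\alpha)$ is fast for $0<\alpha<s(\rho)$. If $\alpha>s(\rho+)$, then $(\rho+2\eps,\alpha-2\eps)$ is not fast for small $\eps$, so $(\rho,\alpha)$ is slow by Theorem \ref{t:dich}. Theorem \ref{t:plane} now follows from \eqref{e:compare} and the Borel--Cantelli lemma.

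On the torus, except with exponentially small probability, the first $\lfloor\rho n^2\rfloor$ chips lie between Poisson configurations of densities $\rho-\eps$ and $\rho+\eps$. Hence Theorem \ref{t:torus} holds for all rational $\rho$ by Borel--Cantelli, and for all $\rho$ by monotonicity.
\end{proof}

We will also compare with paraboloids. For $\eta\in\R$, put
$$Y^\pm_\eta(Q)=\sup_{q\in\R^2}X^\pm\big(Q,\ q\cdot y\mp\eta|y|^2\big).$$
The law of $Y^\pm_\eta(Q)$ depends only on the size of $Q$, and $Y_0^\pm(Q_R)\le X^\pm(Q_R,0)+CR$. For a random variable $Z\ge0$ we use the norm $\|Z\|=\inf\{t:\E e^{Z/t}\le2\}$, so that $\P(Z>t)\le2e^{-t/\|Z\|}$. For integers $R\ge1$, set
$$m^\pm(R)=\|Y_0^\pm(Q_R)\|/R,\qquad m(R)=\max\{1,m^+(R),m^-(R)\}.$$
These numbers depend on $(\rho,\alpha)$ and are finite by \eqref{e:trivial}.

\section{Valleys and ridges}\label{s:valley}

Here we show that if flat subsolutions fail to exist with a probability that is not too small, then flat supersolutions almost always exist at a slightly lower density. Fix $\theta=10^{-8}$.

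\begin{prop}\label{p:exclusion}
Let $\rho,\alpha>\eps>0$, let $L$ be a sufficiently large integer, and put $\Lambda=\exp((\log L)^{0.7})$ and $\gamma=\exp(-(\log L)^{0.8})$. Let $p\in[-1,1]^2$ and $D\ge L/\Lambda$. Suppose that at $(\rho,\alpha)$
$$m(R)\le\Lambda D/L\ \text{ for all }R\le L,\qquad \P(X^+(Q_L,p)>D)\ge\gamma .$$
Then at $(\rho-\eps,\alpha+\eps)$, with probability at least $1-\gamma$, we have $X^-(Q_{L\Lambda},b)\le D$ for all functions $b$ with the following property: on every box $\bar Q_{3L}(x)$ there is an affine function $b_x$ with slope in $p+\Z^2$ such that $b\le b_x\le b+\theta D$.
\end{prop}

\begin{proof}
Put $\beta=\alpha+\eps$ and $\ell=\lfloor L/\Lambda^2\rfloor$. A \emph{profile at $x$} is a function $f:\Z^2\to[0,1]$ with $f(x)\le\theta$ and the following property.
\begin{itemize}
\item[(P)] If $A\subseteq Q_{2\ell}(x)$ and $\lambda$ is affine, with $\lambda\le1$ on $\bar A$ and $\lambda\le f$ on $\partial A$, then $f\ge\lambda-\theta$ on $A$.
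\end{itemize}
A profile $f$ at $x$ is a \emph{valley} if $\{f<1\}\subseteq Q_{2L}(x)$ and $p+Df$ is an $\alpha$-supersolution on $\{f<1\}$. It is a \emph{ridge} if $p-Df$ is a $\beta$-subsolution on $\{f<1\}\cap Q_{3L}(x)$. The existence of a valley at $x$ is a decreasing event, and that of a ridge is an increasing event.

If $f$ is a valley and $f'$ a ridge, at points within distance $L$ of each other, then
\begin{equation}\label{e:disjoint}
f+f'\ge1 .
\end{equation}
Otherwise a minimum point of $f+f'$ would contradict Lemma \ref{l:basic}(a).

Suppose that the conclusion of the proposition fails.

\begin{claim}\label{c:exist}
With $\P_\rho$-probability at least $\gamma/2$ there is a valley at a point of $Q_L$. With $\P_{\rho-\eps}$-probability at least $\gamma/2$ there is a ridge at a point of $Q_{L\Lambda}$.
\end{claim}
\begin{proof}
At $(\rho-\eps,\beta)$ we have $\|Y_0^-(Q_{2\ell})\|\le2D/\Lambda$, by the hypothesis and monotonicity. So with probability at least $1-\gamma/2$ we have $Y_0^-(Q_{2\ell}(x))\le\theta D$ for all $x\in Q_{L\Lambda}$. Assume this, and assume that $h=X^-(Q_{L\Lambda},b)>D$ for some $b$ as in the statement.

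Let $\Psi$ be the least supersolution on $Q_{L\Lambda}$ above $b$, and let $\Psi-b$ attain its maximum $h$ at $x$. Define
$$f=\min\{1,(b_x+h-\Psi)/D\}\quad\text{on }\bar Q_{3L}(x)\cap\bar Q_{L\Lambda},$$
and $f=1$ elsewhere. Then $f\ge0$ and $f(x)\le\theta$. Where $f<1$ we have $\Psi>b$, so $\Psi$ is a subsolution there. By Lemma \ref{l:basic}(b), $p-Df$ is a subsolution on $\{f<1\}\cap Q_{3L}(x)$.

To check (P) we may assume $A\subseteq\{f<1\}$. There is a supersolution $\psi$ on $Q_{2\ell}(x)$ with $0\le\psi-(b_x+h-D\lambda)\le\theta D$. It satisfies $\psi\ge b$ on $\bar A$ and $\psi\ge\Psi$ on $\partial A$. By the mirror image of Lemma \ref{l:basic}(d), $\psi\ge\Psi$ on $A$, which gives (P). So $f$ is a ridge.

The mirror argument on $Q_L$, with $b=b_x=p$ and speed $\alpha$, gives a valley. Here $\{f<1\}\subseteq Q_L\subseteq Q_{2L}(x)$.
\end{proof}

Let $B$ be the closed disc of radius $\ell$ around the origin, and let $f$ be a profile at $x\in B$. For $t\in(2\theta,1]$, let $K_t$ be the lattice component of $x$ in $\{f<t\}\cap B$. Let $E_t$ be the set of points where edges from $K_t$ to the outside of $B$ meet the boundary circle, and let $H_t$ be its convex hull. The set $E_t$ is nonempty, since otherwise (P) with $\lambda=t$ gives $f(x)>\theta$. Moreover,
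\begin{equation}\label{e:hull}
\dist(y,H_t)\le3\ell\,(f(y)+\theta)/t+1\qquad(y\in K_t).
\end{equation}
To see this, take a supporting line of $H_t$ and let $d$ be the signed distance from it, with $d\le0$ on $H_t$. Then (P) applies to $A=K_t$ and $\lambda=t(d-1)/(3\ell)$.

Fix a finite set of lines through the origin whose directions are $\theta$-dense. Call $f$ \emph{aligned} with such a line $e$ if $|x|\le\theta\ell$ and $H_{1/2}$ lies within distance $60\theta\ell$ of $e$.

\begin{claim}\label{c:align}
Suppose that every disc of radius $\theta\ell$ centered in $B$ contains a point with a valley and a point with a ridge. Then there are an aligned valley and an aligned ridge.
\end{claim}
\begin{proof}
Take a valley or a ridge $f$ at a point $x$ with $|x|\le\theta\ell$. Let $f'$ be a profile of the other kind at any $x'\in B$, and mark its sets with primes. By \eqref{e:disjoint}, the connected sets $K_{1/2}$ and $K'_{1/2}$ are disjoint. By planarity, $E_{1/2}$ and $E'_{1/2}$ do not interlace on the circle, so $H_{1/2}\cap H'_{1/2}=\emptyset$.

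By \eqref{e:hull}, $x'$ is within $13\theta\ell$ of $H'_{1/2}$. Since such points $x'$ are $\theta\ell$-dense, $H_{1/2}$ contains no disc of radius $15\theta\ell$. The width of a planar convex set is at most three times its inradius, so $H_{1/2}$ lies in a strip of width $45\theta\ell$. By \eqref{e:hull} again, it comes within $14\theta\ell$ of the origin. Hence $f$ is aligned.
\end{proof}

\begin{claim}\label{c:cross}
Let $f'$ be a ridge aligned with $e'$. Let $f$ be a valley defined with a slope $\tilde p\in[-1,1]^2$ in place of $p$, and aligned with $e$ after a translation of length at most $\theta\ell$. Then the angle between $e$ and $e'$ is less than $\pi/4$.
\end{claim}
\begin{proof}
By \eqref{e:hull}, the profile $f$ satisfies
\begin{equation}\label{e:V}
\dist(y,e)\le6\ell f(y)+70\theta\ell\qquad(y\in K_{1/2}).
\end{equation}
For $t=\sqrt\theta$, the set $E_t\subseteq E_{1/2}$ lies near the two ends of the diameter along $e$. By \eqref{e:hull}, $H_t$ comes within $\ell/2$ of the origin, so $E_t$ has points near both ends. Hence a lattice path on which $f<\sqrt\theta$ runs from one end to the other, within $7\sqrt\theta\,\ell$ of $e$. The same is true for $f'$ and $e'$.

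If the angle is at least $\pi/4$, the two paths share a vertex $y_0$. Let $A$ be the component of $y_0$ in $\{f+f'<\frac1{100}\}\cap\frac12B$. By \eqref{e:V}, $A$ is within $0.07\ell$ of both lines, so $A\subseteq\frac15B$. Thus $f+f'\ge\frac1{100}$ on $\partial A$. Since $D\ge\Lambda\ell$, the function
$$(p-Df')-(\tilde p+Df)$$
is at least $-3\sqrt\theta D$ at $y_0$ and at most $(\theta-\frac1{100})D$ on $\partial A$. Its maximum over $\bar A$ is therefore attained in $A$, contradicting Lemma \ref{l:basic}(a).
\end{proof}

Let $r=\lfloor\theta\ell/10\rfloor$. The box $Q_{L\Lambda}$ is covered by $C\Lambda^6$ translates of $Q_r$. So the two events of Claim \ref{c:exist}, with $Q_r$ in place of the larger boxes, have probability at least $\gamma^2\ge\exp(-(\log r)^{0.9})$. By the sharp threshold Lemma \ref{l:sharp}, at every density in $[\rho-\frac23\eps,\rho-\frac13\eps]$ the box $Q_{2r}$ contains both a valley point and a ridge point with probability $1-o(1)$. At these densities the hypothesis of Claim \ref{c:align} thus holds with probability $1-o(1)$.

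In particular, there is a line $e$ such that at density $\rho-\frac13\eps$ a valley aligned with $e$ exists with probability at least $c$. This event is decreasing. By Lemma \ref{l:sharp}, at density $\rho-\frac23\eps$ one of its translates by $Q_{2r}$ occurs with probability $1-o(1)$. The same holds after rotating both $e$ and $p$ by a right angle. At this density an aligned ridge also exists with probability $1-o(1)$. Its line makes an angle of at least $\pi/4$ with $e$ or with $e^\perp$, which contradicts Claim \ref{c:cross}.
\end{proof}

\section{The growth of the oscillation}\label{s:growth}

The aim of this section is an a priori bound on $m$. If the bound fails, the dichotomy holds for a different reason.

\begin{prop}\label{p:growth}
Let $\rho,\alpha>\eps>0$. If $(\rho+\eps,\alpha-\eps)$ is not fast and $(\rho-\eps,\alpha+\eps)$ is not slow, then at $(\rho,\alpha)$ we have $m(R)\le\exp((\log R)^{0.6})$ for all large $R$.
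\end{prop}

We first show that subsolutions on small boxes can be combined at the price of some convexity.

\begin{lemma}\label{l:glue}
Let $T\ge L\ge30$ be integers, $\eta\in\R$ and $\kappa>0$. For $z\in\lceil L/10\rceil\Z^2\cap Q_{2T}$ put $Y_z=Y^+_\eta(Q_L(z))$, and call $z$ bad if $Y_z>\kappa L^2/2$. Then
\begin{equation}\label{e:glue}
Y^+_{\eta-\kappa}(Q_T)\le\kappa L^2+C\frac TL\sum_{z\text{ bad}}Y_z .
\end{equation}
If $T/L\ge C$ and $\P(z\text{ is bad})\le(L/T)^5$, then
\begin{equation}\label{e:gluenorm}
\|Y^+_{\eta-\kappa}(Q_T)\|\le C\kappa L^2+C\frac TL\|Y^+_\eta(Q_L)\| .
\end{equation}
The constants $C$ are absolute.
\end{lemma}
\begin{proof}
Let $b=q\cdot y-\eta|y|^2$. Let $\Phi$ be the obstacle solution on $Q_T$ below $b+\kappa|y|^2$, and let $h$ be its largest distance from this obstacle. Put
$$g(y)=\kappa|y|^2+\sum_{z\text{ bad}}\frac{2Y_z}{L}|y-z|,$$
and let $G$ be the maximum of the sum over $\bar Q_T$. Let $\Phi-b-g$ attain its minimum $-h'$ at $x$, so that $h'\ge h$. Choose a grid point $z$ with $|z-x|\le L/10$. Let $\lambda$ be a supporting affine function at $x$ of the convex function obtained from $g$ by deleting the term of $z$, if there is one.

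Put $\tau=0.81\kappa L^2$ if $z$ is good, and $\tau=0.81\kappa L^2+2Y_z$ if $z$ is bad. In both cases
$$g\ge\lambda+\tau\ \text{ on }\partial Q_L(z),\qquad g(x)<\lambda(x)+\tau-Y_z .$$
Take a subsolution $\phi$ on $Q_L(z)$ with $-Y_z\le\phi-(b+\lambda+\tau-h')\le0$.

Suppose that $h>\tau+G$. Then $x\in Q_T$, and $\phi$ lies below the obstacle. Also $\phi\le\Phi$ on the boundary of $Q_L(z)\cap Q_T$, while $\phi(x)>\Phi(x)$. This contradicts Lemma \ref{l:basic}(d). So $h\le\tau+G$, which proves \eqref{e:glue}.

For \eqref{e:gluenorm}, split the grid into $21^2$ classes, each consisting of at most $C(T/L)^2$ disjoint boxes. With $t=2\|Y_z\|$, the Cauchy--Schwarz inequality gives
$$\E\exp\big(Y_z\mathbf 1_{\{z\text{ bad}\}}/t\big)\le1+\sqrt{2(L/T)^5}.$$
By independence, the sum over one class has norm at most $t$ once $T/L$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:growth}]
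Suppose that the bound fails infinitely often. Then $m(R)\exp(-(\log R)^{0.55})$ is unbounded. Choose a large $T$ at which this quantity exceeds $1$ and all its earlier values. By mirror symmetry we may assume $m(T)=m^+(T)$, and we show that $(\rho-\eps,\alpha+\eps)$ is slow. Put
$$L=\lfloor Te^{-\sqrt{\log T}}\rfloor,\qquad K=T/L,\qquad D=m(T)L/K^2 .$$
By the choice of $T$ we have $m(R)\le m(T)$ for $R\le T$. As $T\to\infty$ we also have $m(L)=o(m(T))$ and $D/L\to\infty$.

If $\P(Y_0^+(Q_L)>2D)\le K^{-5}$, apply \eqref{e:gluenorm} with $\eta=0$ and $\kappa=4D/L^2$. Since $Y_0^+(Q_T)\le Y^+_{-\kappa}(Q_T)+C\kappa T^2$, we get
$$m(T)\le Cm(T)/K+Cm(L),$$
which is false for large $T$. Hence $\P(X^+(Q_L,0)>D)>K^{-5}$.

So Proposition \ref{p:exclusion} applies with $p=0$. For $\eta=\theta D/(100L^2)$, every function $b=q\cdot y+\eta|y|^2$ has the property required there: round the slope of a tangent plane to an integer vector. From now on we work at $(\rho-\eps,\alpha+\eps)$. As $T\le L\Lambda$, we obtain
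$$\P(Y^-_\eta(Q_T)>D)\le\gamma,\qquad \|Y^-_\eta(Q_T)\|\le Tm(T)+C\eta T^2\le CK\eta T^2 .$$
Apply the mirror image of \eqref{e:gluenorm} from the scale $T$ to $R_0=\lceil K^2\rceil T$, with $\kappa=\eta/2$. Writing $\eta_0=\eta/2$, we get
$$\|Y^-_{\eta_0}(Q_{R_0})\|\le\xi\eta_0R_0^2,$$
where $\xi=C/K$ is as small as we like.

This estimate improves itself. Let $J$ be a large absolute integer constant, and put $R_j=J^jR_0$ and $\xi_j=2^{-j}\xi$. Suppose that $\|Y^-_{\eta_j}(Q_{R_j})\|\le\xi_j\eta_0R_j^2$. With $\kappa=J\xi_j\eta_0$, a box is bad with probability at most $2e^{-J/2}\le J^{-5}$. So for $\eta_{j+1}=\eta_j-\kappa$, inequality \eqref{e:gluenorm} gives
$$\|Y^-_{\eta_{j+1}}(Q_{R_{j+1}})\|\le2CJ\xi_j\eta_0R_j^2\le\xi_{j+1}\eta_0R_{j+1}^2 .$$
If $\xi\le1/(4J)$, then $\eta_j\ge\eta_0/2$ for all $j$.

Finally, given a large $R$, choose $j$ with $R_j\le R^{1/3}<R_{j+1}$. Use \eqref{e:glue} from $R_j$ to $R$ with $\kappa=\eta_j$. A box is bad with probability at most $2\exp(-2^j)$, which is negligible in $R$. If no box is bad, then $X^-(Q_R,0)\le\eta_jR_j^2\le R^{3/4}$. So $(\rho-\eps,\alpha+\eps)$ is slow.
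\end{proof}

\section{From one scale to all scales}\label{s:pits}

In this section the density $\rho$ is fixed. We track the obstructions to flat subsolutions.

\begin{defn}
A point $x$ is an \emph{$(R,\alpha)$-pit of slope $p$} if there is an $\alpha$-supersolution $\psi$ on $Q_R(x)$ such that $\psi-p$ attains its minimum over $\bar Q_R(x)$ at $x$. We let $\mathcal G(\alpha)$ be the set of slopes $p$ such that, for every $\alpha'<\alpha$, the probability that $0$ is an $(R,\alpha')$-pit of slope $p$ is negligible in $R$.
\end{defn}

Being a pit is a decreasing event, and it persists when $R$ decreases or the speed increases. Adding $|p-p'|\,|y-x|$ to $\psi$ shows that
\begin{equation}\label{e:slack}
\text{an $(R,\alpha)$-pit of slope $p$ is an $(R,\alpha+|p-p'|)$-pit of slope $p'$.}
\end{equation}

\begin{defn}
A set $N\subseteq\R^2$ is \emph{unenclosed} if it meets the boundary of every compact convex set that it meets. It is \emph{admissible} if it is also closed and, for some $C_0\ge1$, meets every segment of length $C_0$. A set is \emph{full} if it contains every compact convex set whose boundary it contains. We write $\Fill(N)$ for the smallest closed full set containing $N$.
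\end{defn}

\subsection{Admissible sets of slopes persist}

Fix an admissible set $N$. Let $\pi(L,\alpha)$ be the probability that some point of $Q_L$ is an $(L,\alpha)$-pit with slope in $N$.

\begin{prop}\label{p:persist}
Suppose that $m^+(R)\le\exp((\log R)^{0.6})$ at speed $\alpha$ for all large $R$. For every $\eps>0$ there is an $L_0$ with the following property. If $\alpha_1<\alpha$ and $\pi(L,\alpha_1)\le\exp(-(\log L)^{0.75})$ for a single $L\ge L_0$, then $N\subseteq\mathcal G(\alpha_1-\eps)$.
\end{prop}

The reason is that a large pit must be surrounded by many small ones. This is the content of the next lemma, which is deterministic. Put
$$\delta=(\log L)^{-1/100},\qquad M=\exp(3(\log L)^{0.6}),\qquad\Gamma=\exp((\log L)^{0.7}).$$

\begin{lemma}\label{l:erosion}
Let $L$ be large, $r\ge L\Gamma$ and $q\in N$. Let $\psi$ be a function on the lattice points of $\{|y|\le r\Gamma\}$ with $\psi\ge q$. Suppose that $\psi(y_0)-q\cdot y_0\le4Mr$ for some $y_0$ with $4r\le|y_0|\le6r$. Then there are $p\in N$ and a point $x'$ with $r\le|x'|\le r\Gamma/2$ such that $\psi(y)+\delta|y-x'|-p\cdot y$ attains its minimum over $\bar Q_L(x')$ at $x'$.
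\end{lemma}
\begin{proof}
After subtracting $q$ and translating $N$, we may assume $q=0$. By the triangle inequality, it suffices to find $p\in N$ and $x$ such that $\psi(y)+\delta|y-x|-p\cdot y$ has a minimum over $\bar Q_L(x')$ at a point $x'$ in the stated range. Put $\mu_0=\delta^{-4}$. For $t\in[r\Gamma^{1/4},r\Gamma^{1/2}]$, let $A_t$ be the set of lattice points with $t\le|y|\le2t$.

\medskip\noindent\textbf{Case 1:} for some such $t$ we have $\psi(y)>\mu_0|y|$ on $A_t$.

Let $\kappa=\delta^2/(100C_0^2)$ and $b(y)=\mu_0t^\kappa|y|^{1-\kappa}$. The number $W=\mu_0(t/r)^\kappa$ is at least $\Gamma^{\kappa/4}>4M$. So $\psi-b$ is less than $-2Wr$ at $y_0$. It is at least $-2Wr$ for $|y|\le2r$, and positive on $A_t$. Its minimum over $\{|y|\le2t\}$ is therefore attained at a point $x$ with $2r<|x|<t$.

Put $\mu=|\nabla b(x)|\in[\mu_0/2,\mu_0\Gamma^{1/2}]$ and $w=8C_0^2|x|/(\delta\mu)$. Then $10L\le w\le|x|/4$. The Hessian of $b$ at $x$ has the eigenvalue $\mu/|x|$ in the tangential direction $\tau$ and $-\kappa\mu/|x|$ in the radial direction. Choose $p\in N$ within distance $C_0$ of $\nabla b(x)$, on the line through $\nabla b(x)$ parallel to $\tau$. For $w/2\le|z|\le w$, Taylor's formula gives
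\begin{align*}
\psi(x+z)-\psi(x)-p\cdot z+\delta|z|
&\ge\frac{\mu(z\cdot\tau)^2}{2|x|}-C_0|z\cdot\tau|-\frac{\kappa\mu w^2}{2|x|}-\frac{C\mu w^3}{|x|^2}+\frac{\delta w}2\\
&\ge\delta w\Big(-\frac1{16}-\frac1{25}-C\delta+\frac12\Big)>0 .
\end{align*}
The left side vanishes at $z=0$. So its minimum over $|z|\le w$ is attained at some $|z|<w/2$, and we take $x'=x+z$.

\medskip\noindent\textbf{Case 2:} there is no such $t$.

Consider the compact convex polygons
$$S_t=\{p:\psi(y)\ge p\cdot y\text{ for all }y\in A_t\}.$$
Each contains $0\in N$, and has a boundary point within distance $\mu_0$ of $0$. We claim that some $p_t\in\partial S_t$ with $|p_t|\le2\mu_0$ is within $\delta/10$ of $N$.

If $S_t$ lies in the disc of radius $2\mu_0$, this holds because $N$ is unenclosed. Otherwise $\partial S_t$ contains an arc of length $\mu_0$ inside that disc. Its total turning is at most $2\pi$, so some subarc of length $2C_0$ turns by at most $C/\mu_0$. The chord of this subarc is longer than $C_0$, so it meets $N$, and it lies within $C/\mu_0\le\delta/10$ of the subarc. This proves the claim.

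Let $t$ run over the values $4^jr\Gamma^{1/4}$ with $0\le j\le\delta^{-11}$, all of which are in the allowed range. A $\delta/10$-separated subset of the disc of radius $2\mu_0$ has at most $C\delta^{-10}$ points. So there are $t$ and $t'\ge4t$ with $|p_t-p_{t'}|\le\delta/10$. Choose $p\in N$ with $|p-p_t|\le\delta/10$, and $x\in A_t$ with $\psi(x)=p_t\cdot x$.

The function $\psi(y)+\delta|y-x|-p\cdot y$ is at most $\delta|x|/10$ at $x$. On $A_{t'}$ it is at least
$$-\delta|y|/5+\delta(|y|-|x|)\ge\delta|x|/2 .$$
For $|y|\le r$ it is at least $-3\mu_0r+\delta(|x|-r)\ge\delta|x|/2$. So its minimum over $\{|y|\le2t'\}$ is attained at a point $x'$ with $r<|x'|<t'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:persist}]
Suppose that $\pi(L,\alpha_1)\le e^{-h}$, where $L$ is large and $(\log L)^{0.75}\le h\le(\log L)^2$. Put $T=\lfloor L\min\{e^{h/10},L\}\rfloor$. We show that
\begin{equation}\label{e:step}
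\pi(T,\alpha_1-\delta)\le e^{-h'},\qquad h'=\min\{h(\log T)^{0.04},(\log T)^2\}.
\end{equation}

By the bound on $m^+$, outside an event of probability $\exp(-(\log L)^3)$ we have $Y_0^+(Q_R(x))\le MR$ at speed $\alpha$ for all $x\in Q_T$ and $L\le R\le T$. Assume this, and let $x\in Q_T$ be a $(T,\alpha_1-\delta)$-pit of slope $q\in N$. Translate so that $x=0$ and $\psi(0)=0$.

Let $r_j=\lceil L\Gamma^{2j}\rceil$ for $1\le j\le J$, where $J$ is the largest integer with $r_J\Gamma\le T$. Then $J\ge c(\log L)^{0.05}$. Compare $\psi$ with an $\alpha$-subsolution $\phi$ on $Q_{4r_j}$ for which $\phi-q$ oscillates by at most $4Mr_j$. By Lemma \ref{l:basic}(a), $\psi-q\le4Mr_j$ somewhere on $\partial Q_{4r_j}$. So Lemma \ref{l:erosion} applies with $r=r_j$.

We obtain $J$ points at mutual distance at least $10L$, each of which is an $(L,\alpha_1)$-pit with slope in $N$. Round them to $L\Z^2$. Then $J$ translates of the event defining $\pi(L,\alpha_1)$ occur, chosen among $C(T/L)^2$ candidates, and they depend on disjoint boxes. This has probability at most
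$$\big(C(T/L)^2e^{-h}\big)^J\le e^{-hJ/2},$$
and \eqref{e:step} follows.

Now iterate \eqref{e:step}, starting from $h=(\log L)^{0.75}$. The ratio $h/(\log L)^2$ gains a factor of at least $(\log L)^{0.03}$ in each step until it equals $1$, which takes at most $42$ steps. From then on each step squares the scale. The total loss of speed is at most
$$42(\log L)^{-1/100}+\sum_{i\ge0}(2^i\log L)^{-1/100},$$
which is less than $\eps$ if $L_0$ is large. Every large $R$ lies between some scale $L'$ of the iteration and its square. So $0$ is an $(R,\alpha_1-\eps)$-pit with slope in $N$ with probability at most $\exp(-(\log R)^2/4)$.
\end{proof}

\subsection{Finite piles fill convex curves}

\begin{prop}\label{p:full}
For $\alpha>0$, the set $\mathcal G(\alpha)$ is closed and full. If $0\in\mathcal G(\alpha)$, then $(\rho,\alpha')$ is fast for every $\alpha'\in(0,\alpha)$.
\end{prop}
\begin{proof}
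The set is closed by \eqref{e:slack}. Let $S$ be compact and convex with $\partial S\subseteq\mathcal G(\alpha)$. Let $p\in S$, $\alpha'<\alpha$ and $\eps=(\alpha-\alpha')/3$. Call $y$ \emph{$R$-bad} if it is an $(R,\alpha'+\eps)$-pit with slope within $\eps$ of $\partial S$. By \eqref{e:slack} and the compactness of $\partial S$, this has probability negligible in $R$.

Choose a convex body $S'$ with smooth support function that contains the $\eps/2$-neighborhood of $S$ and lies in its $\eps$-neighborhood. Put $b(y)=\min_{q\in S'}q\cdot y$. Then $b(y)\le p\cdot y-\eps|y|/2$, and for $y\ne0$ the gradient $\nabla b(y)\in\partial S'$ is within $\eps$ of $\partial S$.

Modify $b$ in the unit disc to make it smooth, and rescale by a large factor $r_0$. This gives a smooth function $\tilde b$ that equals $b$ for $|y|\ge r_0$, and whose Hessian has norm at most $C/\max\{r_0,|y|\}$. Fix a small $c_1>0$, independent of $r_0$, such that for $|y|\ge r_0$
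\begin{equation}\label{e:taylor}
\tilde b(y')\ge\tilde b(y)+\nabla b(y)\cdot(y'-y)-\eps|y'-y|\qquad\text{on }\bar Q_{c_1|y|}(y).
\end{equation}

Call $z$ a \emph{source up to radius $R$} if
\begin{itemize}
\item[(i)] $\sigma\ge4\alpha+4$ on $Q_{r_0}(z)$, and
\item[(ii)] no $y$ with $r_0\le|y-z|\le R$ is $c_1|y-z|$-bad.
\end{itemize}
Fix $r_0$ so large that (ii) has probability at least $\frac12$ for all $R$, and that (i) makes $\tilde b(\cdot-z)$ an $\alpha$-subsolution on $Q_{r_0}(z)$, by Lemma \ref{l:basic}(c). In the mirror image, (i) is replaced by $\sigma=0$ on $Q_{r_0}(z)$. This works by the second part of Lemma \ref{l:basic}(c), because $\alpha>0$. Both events are increasing, so by Harris's inequality $z$ is a source with probability at least some $c>0$, uniformly in $R$.

The box $Q_{\sqrt R}$ contains $c\sqrt R$ points that are sources up to radius $R^{1/4}$ independently of each other. The probability that some point of $Q_R$ is $c_1R^{1/4}$-bad is negligible. So, except with negligible probability, some $z\in Q_{\sqrt R}$ is a source up to radius $R/2$.

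Suppose that in addition $0$ is an $(R,\alpha')$-pit of slope $p$, with $\psi(0)=0$. The function $\psi-\tilde b(\cdot-z)$ is at most $C\sqrt R$ at $0$, and at least $\eps R/4-C\sqrt R$ where $|y-z|\ge R/2$. So it attains its minimum over $\bar Q_R$ at some $y$ with $|y-z|<R/2$. If $|y-z|<r_0$, this contradicts (i) and Lemma \ref{l:basic}(a). Otherwise \eqref{e:taylor} shows that $y$ is $c_1|y-z|$-bad, contradicting (ii). Hence $p\in\mathcal G(\alpha)$, and $\mathcal G(\alpha)$ is full.

For the last statement, let $\Phi\le0$ be the obstacle solution on $Q_T$ at speed $\alpha'$, extended by zero. Suppose that its minimum $\Phi(x)$ is below $-T^{3/4}$, and put $R=T^{1/4}$. By \eqref{e:trivial}, outside an event of negligible probability there is a supersolution $\psi$ on $Q_R(x)$ with $\Phi(x)\le\psi<0$. Then $\min\{\Phi,\psi\}$ is a supersolution on $Q_R(x)$, so $x$ is an $(R,\alpha')$-pit of slope $0$. A union bound over $x$ finishes the proof.
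\end{proof}

\section{Coloring the slopes}\label{s:final}

It remains to see that the two propositions of Section \ref{s:pits} reach the slope $0$. Tile the plane by closed squares of side $1/k$ centered at the points of $\frac1k\Z^2$. Color the tiles with $+$ and $-$, invariantly under $\Z^2$ and under the rotation by a right angle. Let $A^\pm$ be the union of the tiles of each color.

\begin{lemma}\label{l:color}
There are sets $N^\pm\subseteq A^\pm$, each admissible or empty, such that $\Fill(N^+)\cup\Fill(N^-)=\R^2$.
\end{lemma}
\begin{proof}
Let $N^\pm$ be the union of all unenclosed subsets of $A^\pm$. It is unenclosed and has the symmetries of the coloring. Adding a component of $A^\pm$ that meets an unenclosed set keeps that set unenclosed. So $N^\pm$ is a union of components of $A^\pm$. In particular it is closed, and $\partial N^\pm\subseteq A^\mp$.

Every square block of tiles is crossed by one of the colors. So one color, say $+$, joins two tiles that differ by a nonzero integer vector. Then $A^+$ contains a periodic unbounded curve, its rotated copy, and all their integer translates. These curves are unenclosed, so they lie in $N^+$. They cut the plane into pieces of bounded diameter. Hence $N^+$ is admissible.

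Put $F^\pm=\Fill(N^\pm)$. The union of $N^\pm$ with those components of its complement that lie in $F^\pm$ is closed. It is also full, because a component that meets a convex set either meets its boundary or lies inside it. So this union is $F^\pm$, and $\partial F^\pm\subseteq\partial N^\pm$.

We claim that $\partial F^\pm$ is unenclosed. Suppose that a compact convex set $S$ meets $\partial F^\pm$ but $\partial S$ does not. As $\partial S$ is connected, it lies in the interior of $F^\pm$ or outside $F^\pm$. In the first case $S$ lies in the interior of $F^\pm$ by fullness, which is impossible. In the second case $S$ meets $N^\pm$ and $\partial S$ does not, which is also impossible.

It follows that $\partial F^\pm\subseteq N^+\cap N^-$. Every tile containing a point of $N^+\cap N^-$ lies in $N^+\cup N^-$. So the nonempty closed set $F^+\cup F^-$ is open, and it equals $\R^2$.

If $F^+=\R^2$, replace $N^-$ by the empty set. Otherwise we check that $N^-$ is admissible. A segment that misses $N^-$ misses $\partial F^+$, so it lies in $F^+$ or in its complement. Segments in the complement miss $N^+$, so their length is bounded. If $F^+$ contained arbitrarily long segments, it would contain a line, being closed and periodic. It would then contain the rotated line and all integer translates of both. These bound rectangles that cover the plane, so $F^+=\R^2$, a contradiction.
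\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dich}]
It suffices to show, for small $\eps$, that $(\rho+\eps,\alpha-4\eps)$ is fast or $(\rho-\eps,\alpha+4\eps)$ is slow. By Proposition \ref{p:growth}, we may assume that $m(R)\le\exp((\log R)^{0.6})$ at $(\rho,\alpha)$ for all large $R$. By monotonicity, the same bound holds for $m^-$ at $(\rho-\eps,\alpha+\eps)$.

Fix $k\ge10/\eps$, let $L$ be large, and put $D=\eps L/10$ and $\gamma=\exp(-(\log L)^{0.8})$. Give the tile centered at $p$ the color $+$ if
$$\P(X^+(Q_L,p)>D)<\gamma\quad\text{at }(\rho,\alpha),$$
and the color $-$ otherwise. This coloring has the required symmetries. By Proposition \ref{p:exclusion}, if the tile of $p$ has color $-$, then
$$\P(X^-(Q_L,p)>D)\le\gamma\quad\text{at }(\rho-\eps,\alpha+\eps).$$

Let $R=\lfloor L/4\rfloor$. Suppose that $\phi$ is an $\alpha$-subsolution on $Q_L$ such that $\phi-p$ oscillates by at most $D$. Let $q$ lie in the tile of $p$, and let $x\in Q_R$. Then
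$$\tilde\phi(y)=\phi(y)+(q-p)\cdot y-\tfrac\eps2|y-x|$$
is an $(\alpha-0.6\eps)$-subsolution, and $\tilde\phi-q$ is larger at $x$ than anywhere on $\partial Q_R(x)$. By Lemma \ref{l:basic}(a), $x$ is not an $(R,\alpha-\eps)$-pit of slope $q$. Since $X^+(Q_L,p)$ is periodic in $p$, the probability that $Q_R$ contains such a pit with slope in $A^+$ is at most $k^2\gamma\le\exp(-(\log R)^{0.75})$. The mirror statement holds for $A^-$, at density $\rho-\eps$ and speed $\alpha+2\eps$.

Take $N^\pm$ from Lemma \ref{l:color}. There are only finitely many colorings for our $k$, so we may assume that $R$ exceeds the threshold $L_0$ of Proposition \ref{p:persist} and of its mirror image for all of them.

If $0\in\Fill(N^+)$, then $N^+\subseteq\mathcal G(\alpha-2\eps)$ by Proposition \ref{p:persist}. By Proposition \ref{p:full}, $0\in\mathcal G(\alpha-2\eps)$, and $(\rho,\alpha-3\eps)$ is fast. Otherwise $0\in\Fill(N^-)$, and the mirror images of the two propositions show that $(\rho-\eps,\alpha+4\eps)$ is slow.
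\end{proof}

\appendix
\section{A sharp threshold for Poisson chips}

We use the following inequality of Talagrand \cite[Theorem 1.1 and Corollary 1.2]{Tal}. Let $A$ be a monotone event of finitely many independent bits, each equal to $1$ with probability $p$. If every bit is pivotal for $A$ with probability at most $\iota$, then
\begin{equation}\label{e:tal}
\Big|\frac{d}{dp}\P(A)\Big|\ge\frac{c\,\log(1/\iota)}{p(1-p)\log\frac2{p(1-p)}}\,\P(A)(1-\P(A)),
\end{equation}
where $c>0$ is absolute. We make the pivotal probabilities small by translating the event, an idea also used in \cite{DRT}.

\begin{lemma}\label{l:sharp}
Let $\rho>\eps>0$ and let $r$ be a sufficiently large integer. Let $E$ be an increasing event depending on $\sigma$ in $Q_{r^2}$, and let $E_R$ be the union of its translates by the vectors of $Q_R$. If $\P_\rho(E_r)\ge\exp(-(\log r)^{0.9})$, then
$$\P_{\rho+\eps}(E_{2r})\ge1-\exp(-(\log r)^{0.9}).$$
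For decreasing events the same holds with $\rho-\eps$ in place of $\rho+\eps$.
\end{lemma}
\begin{proof}
Let $k=\lceil(\log r)^2\rceil$. Under $\tilde\P_t$, let each $\sigma(x)$ be a sum of $k^2$ independent bits with parameter $t/k^2$. For fixed $t'<t<t''$ and large $r$, this binomial law is stochastically dominated by Poisson$(t'')$. It dominates Poisson$(t')$ conditioned to be at most $k$, as one sees by comparing the ratios of consecutive probabilities. Conditioning in this way at all sites of $Q_{2r^2}$ changes probabilities by at most $e^{-k}$.

It therefore suffices to prove the following for a fixed compact interval $I\subset(0,\infty)$ of positive length. For some $R\in[r,2r]$, the logarithm of $\tilde\P_t(E_R)/(1-\tilde\P_t(E_R))$ changes by at least $c\log r/\log\log r$ as $t$ crosses $I$. We may assume that these events are nontrivial under $\tilde\P_t$.

Put $w=\lfloor\sqrt r\rfloor$, $A_j=E_{r+jw}$ and $f_j(t)=\tilde\P_t(A_j)$ for $0\le j\le w$. For some $j<w$ we have $\int_I(f_{j+1}-f_j)\le|I|/w$. Also $\int_I|f'_{j+1}|\le1$. So for all $t\in I$ outside a set of measure $o(1)$,
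$$f_{j+1}(t)-f_j(t)\le\tfrac12r^{-1/5},\qquad|f'_{j+1}(t)|\le\sqrt r .$$

Fix such a $t$. Suppose that conditioning one bit at a site $z$ to take its favorable value raises the probability of $A_j$ by more than $r^{-1/5}$. All translates of $A_j$ by $Q_w$ lie in $A_{j+1}$. So conditioning a bit at any site of $Q_w(z)$ raises the probability of $A_{j+1}$ by at least $\frac12r^{-1/5}$. Russo's formula then gives $|f'_{j+1}(t)|\ge\frac12k^{-2}w^2r^{-1/5}>\sqrt r$, a contradiction.

Thus every bit is pivotal for $A_j$ with probability at most $Ck^2r^{-1/5}\le r^{-1/6}$. By \eqref{e:tal}, $|f_j'|\ge cf_j(1-f_j)\log r/\log k$ at all these $t$. As $f_j$ is monotone, integrating over $I$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} S. Armstrong and P. Cardaliaguet, \emph{Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions}, J. Eur. Math. Soc. 20 (2018), 797--864.
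\bibitem{AS} S. Armstrong and C. Smart, \emph{Quantitative stochastic homogenization of elliptic equations in nondivergence form}, Arch. Ration. Mech. Anal. 214 (2014), 867--911.
\bibitem{BCFV} F. Bagnoli, F. Cecconi, A. Flammini and A. Vespignani, \emph{Short-period attractors and non-ergodic behavior in the deterministic fixed-energy sandpile model}, Europhys. Lett. 63 (2003), 512--518.
\bibitem{BLS} A. Bj\"orner, L. Lov\'asz and P. Shor, \emph{Chip-firing games on graphs}, European J. Combin. 12 (1991), 283--291.
\bibitem{BR1} A. Bou-Rabee, \emph{Convergence of the random Abelian sandpile}, arXiv:1909.07849.
\bibitem{BR2} A. Bou-Rabee, \emph{A shape theorem for exploding sandpiles}, arXiv:2102.04422.
\bibitem{BCX} A. Bu, Y. Choi and M. Xu, \emph{An exact bound on the number of chips of parallel chip-firing games that stabilize}, Arch. Math. 119 (2022), 471--478.
\bibitem{CSW} L. Caffarelli, P. Souganidis and L. Wang, \emph{Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media}, Comm. Pure Appl. Math. 58 (2005), 319--361.
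\bibitem{DSZ} A. Davini, R. Saona and B. Ziliotto, \emph{Stochastic homogenization of HJ equations: a differential game approach}, arXiv:2406.18404.
\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion, \emph{A new computation of the critical point for the planar random-cluster model with $q\ge1$}, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018), 422--436.
\bibitem{FS} W. Feldman and P. Souganidis, \emph{Homogenization and non-homogenization of certain non-convex Hamilton--Jacobi equations}, arXiv:1609.09410.
\bibitem{FLP} A. Fey, L. Levine and Y. Peres, \emph{Growth rates and explosions in sandpiles}, J. Stat. Phys. 138 (2010), 143--159.
\bibitem{GZ} G. Garnier and B. Ziliotto, \emph{Percolation games}, arXiv:2110.12227.
\bibitem{KLT} V. Kiss, L. Levine and L. T\'othm\'er\'esz, \emph{The devil's staircase for chip-firing on random graphs and on graphons}, Random Structures Algorithms 66 (2025), e21255.
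\bibitem{Levine} L. Levine, \emph{Parallel chip-firing on the complete graph: devil's staircase and Poincar\'e rotation number}, Ergodic Theory Dynam. Systems 31 (2011), 891--910.
\bibitem{PS} W. Pegden and C. Smart, \emph{Convergence of the Abelian sandpile}, Duke Math. J. 162 (2013), 627--642.
\bibitem{Tal} M. Talagrand, \emph{On Russo's approximate zero-one law}, Ann. Probab. 22 (1994), 1576--1587.
\bibitem{WL} D. Wang and N. Lannan, \emph{All parallel chip-firing games with $2|E|-|V|<|\sigma|<2|E|$ have period $2$}, arXiv:2608.04153.
\bibitem{Ziliotto} B. Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton--Jacobi equations: a counterexample}, arXiv:1512.06375.
\end{thebibliography}
\end{document}
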